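\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\E}{\mathbb{E}}

\title{Low and Light Trees in General Graphs, and\\ Tight Lower Bounds for Bicriteria Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a weighted $n$-vertex graph has a spanning tree of depth $h$ and weight $W$. We ask for which $s$ and $\beta$ one can efficiently find a spanning tree of depth $sh$ and weight $\beta W$. Marathe et al.\ achieved $s,\beta=O(\log n)$, and Kapoor and Sarwat achieved $s=\beta\cdot n^{O(1/\beta)}$. Earlier hardness results stop at small constant values of $s$.

We show that the tradeoff of Kapoor and Sarwat is optimal up to the constant in the exponent. There is an absolute constant $c>0$ such that for every constant $\beta$, achieving $s=n^{c/\beta}$ is NP-hard. Under the Exponential Time Hypothesis the bound extends to all $\beta$ up to order $\log n/(\log\log n)^3$. In particular, the weight guarantee of Marathe et al.\ is nearly optimal.

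We also show that a depth increase by a factor of $2$ already suffices for $\beta=O(\log n)$ in quasi-polynomial time. Altogether, the best ratio attainable in quasi-polynomial time is $\Theta(\log n/\log s)$ whenever $\log s\ge(\log\log n)^3$, and is within a factor $O((\log\log n)^3)$ of this value for every $s\ge2$.
\end{abstract}

\section{Introduction}

\subsection{Background and Main Results}

A spanning tree that is used for communication should be \emph{light}, that is, of small total weight. It should also be \emph{low}: every vertex should reach the root in few hops. Dinitz, Elkin and Solomon \cite{DES08} determined how these requirements interact in metric spaces. For $h\ge\log n$, depth $h$ is compatible with weight $O(\Psi)$ times that of the minimum spanning tree, where $h=\Theta(\Psi\cdot n^{1/\Psi})$, and this cannot be improved even for points on a line.

Their trees may join any two points directly, while a network offers only its own edges. They showed by example that in a general graph, the product of depth and lightness may be $\Omega(n)$ for every spanning tree. The meaningful benchmark in a graph is therefore the lightest low tree that this graph has.

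Let $\OPT_h$ be the minimum weight of a spanning tree of depth at most $h$. An \emph{$(s,\beta)$-approximation} returns a spanning tree of depth at most $s\cdot h$ and weight at most $\beta\cdot\OPT_h$. We call $s$ the \emph{slack} and $\beta$ the \emph{ratio}. The problem is known as the bounded-diameter, hop-constrained, or length-constrained minimum spanning tree problem. Marathe et al.\ \cite{MRS98} gave an $(O(\log n),O(\log n))$-approximation, and posed the improvement of their guarantees as an open direction. Kapoor and Sarwat \cite{KS07} traded slack for ratio along the curve found in \cite{DES08} for metric spaces: ratio $O(\Psi)$ with slack $O(\Psi\cdot n^{1/\Psi})$.

The lower bounds known to us hold only for small constant slack \cite{NS97,HH25}; see \cite{CJ26,HHJK26} for recent accounts. They leave open whether, say, polylogarithmic slack allows a constant ratio. We prove the following, where $c>0$ is an absolute constant.

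\begin{enumerate}
\item For every constant $\beta\ge1$, there is no polynomial-time $(n^{c/\beta},\beta)$-approximation unless $\mathrm{P}=\mathrm{NP}$. The bound extends to $\beta\le\log^{1-\epsilon}n$, for any constant $\epsilon>0$, unless NP has quasi-polynomial algorithms. Under the Exponential Time Hypothesis (ETH) it extends to $\beta\le c\log n/(\log\log n)^3$. (Theorem \ref{thm:hard}.)

\item For every integer $1\le j\le\log^*n$, there is a deterministic quasi-polynomial algorithm with slack $j$ and ratio
\[
O\left(\frac{\log n}{\log\log n}\cdot\max\{1,\log^{(j)}n\}\right),
\]
where $\log^{(j)}$ is the $j$-fold logarithm. In particular, slack $2$ gives ratio $O(\log n)$. (Theorem \ref{thm:low}.)

\item Consequently, under ETH and for every slack $2\le s\le n^c$, the best ratio of a quasi-polynomial algorithm is
\[
\Omega\left(\frac{\log n}{\log s+(\log\log n)^3}\right)\qquad\mbox{and}\qquad O\left(\frac{\log n}{\log s}\right).
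\]
(Corollaries \ref{cor:hard} and \ref{cor:upper}. The constant in the lower bound depends on the exponent of the running time.)
\end{enumerate}

For $\log s\ge(\log\log n)^3$ the two bounds agree up to a constant factor, and the upper bound is achieved in polynomial time. For smaller slack a gap of $O((\log\log n)^3)$ remains, which we do not close.

Like the example of \cite{DES08}, our hard instances have only two edge weights and are \emph{metric graphs}: every edge is a minimum-weight path between its endpoints. The lower bounds also hold when hop-diameter replaces depth. They carry over to Steiner trees and to general edge lengths, which contain our problem as a special case.

\subsection{Minimum Depth under a Weight Budget}

The first result can be read with the two criteria exchanged. Given a budget $W$, we seek the lowest spanning tree of weight at most $W$. If the budget may be exceeded by a constant factor $\beta\ge2$, the depth can be approximated within $n^{O(1/\beta)}$ \cite{KS07}. We show that approximating it within $n^{c/\beta}$ is NP-hard. Thus a polynomial loss in depth survives every constant violation of the budget, and its exponent is $\Theta(1/\beta)$.

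\subsection{Constant Slack}

With general edge lengths and no slack, the problem is equivalent to directed Steiner tree. Hershkowitz and Huang \cite{HH25} showed that it remains hard within $\log^{2-\epsilon}n$ for every slack below $2$, unless NP has randomized quasi-polynomial algorithms. Their proof reduces from group Steiner tree, so it applies to quasi-polynomial algorithms too.

Our algorithm also handles polynomially bounded integer lengths, and it shows that the constant $2$ is exact. For quasi-polynomial algorithms the best ratio drops from $\log^{2-o(1)}n$ to $O(\log n)$ when the slack reaches $2$. By our lower bound it then stays $\log^{1-o(1)}n$ up to slack $2^{\log^{o(1)}n}$. A polynomial-time $(2,O(\log n))$-approximation was once announced in \cite{NS97} and later retracted (see \cite{HH25}). We obtain these parameters, but only in quasi-polynomial time.

\subsection{Overview and Our Techniques}

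Slack defeats the usual reductions from covering problems, since an uncovered element can reach the root through a covered one. With slack $s$ such detours can be chained about $s$ times. The algorithm of \cite{KS07} works in $\log n/\log s$ rounds and pays $O(\OPT_h)$ in each. To match it, we must force a payment at each of these scales despite the detours.

Our instance has a series-parallel \emph{backbone}, made of nested \emph{blocks} of $k$ levels. Blocks are grouped into \emph{types}, and each type has a \emph{hub} that is joined to the blocks of this type by long, cheap paths. If the input formula is satisfiable, one backbone path crosses exactly one block of every type at every level. It serves all hubs at once.

The proof for unsatisfiable formulas has two parts. First, blocks are arranged in chains of length $\Theta(s)$, and a detour through a hub cannot advance along a chain by more than one position. Hence every low subgraph crosses a constant fraction of the types at every level. Second, every backbone path repeats types so often that it is useful for only $O(1)$ levels in total. The number of visits of a path to a random type is a martingale whose variance is kept large by the unsatisfiability, and an entropy-like potential shows that it dies out quickly. Together these force a weight of $\Omega(k)$ times that of the single path.

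For the algorithm, we reach each vertex with probability $1-\eta$ by a random subgraph of depth $h$. The missed vertices can be attached to the reached ones by their own parent edges in the optimal tree. The remaining problem thus has expected optimum at most $\eta\cdot\OPT_h$, so we can afford to solve it crudely.

\subsection{Related Work}

Hershkowitz and Huang \cite{HH24} gave a polynomial-time algorithm with slack $O(1/\epsilon)$ and ratio $O(n^\epsilon/\epsilon)$. Without slack, ratio $n^\epsilon$ is achievable in polynomial time \cite{CCC99} and ratio $O(\log^2n/\log\log n)$ in quasi-polynomial time \cite{GLL19,GN20}. A recent preprint \cite{DST26} reports superpolylogarithmic hardness for directed Steiner tree. Planar graphs admit much better bounds \cite{HH25,CJ26,HHJK26}.

Several ingredients of our proofs are borrowed. Encoding label cover by complementary sets is due to Lund and Yannakakis \cite{LY94}. Composing such an encoding recursively, and analyzing it as a critical branching process, comes from the group Steiner lower bounds of Halperin et al.\ \cite{HKKSW07} and of Halperin and Krauthgamer \cite{HK03}. Terminals that become denser from level to level appear in \cite{IW91} and in the $\Omega(\log\log n)$ hardness of priority Steiner tree by Chuzhoy et al.\ \cite{CGNS08}. Long free edges that tie a group together are used in \cite{HH25}. What we add is the chain structure that withstands polynomially many detours, and an analysis that charges all levels separately with only a constant loss.

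Our algorithm uses the orienteering algorithm of Ghuge and Nagarajan \cite{GN20} and multiplicative weights \cite{FS99}. Its tower of parameters resembles the $\log^*$ argument for asymmetric $k$-center \cite{PV98}.

\subsection{The Structure of the Paper}

Section \ref{sec:prel} fixes notation. Section \ref{sec:net} encodes label cover by a colored graph and analyzes products of this graph. Section \ref{sec:lb} contains the reduction, and Section \ref{sec:inapx} derives the inapproximability results. The algorithms are in Section \ref{sec:ub}. Appendix \ref{app} proves an inequality for the potential function.

\section{Preliminaries}\label{sec:prel}

An instance consists of an undirected graph $G=(V,E)$ with positive integer weights $\omega$, a root $rt$, and an integer $h<n=|V|$ such that some spanning tree has depth at most $h$. The \emph{hop-radius} of a spanning subgraph is the largest hop-distance in it from $rt$ to a vertex. A BFS tree of the subgraph has this depth and no greater weight, so we need not distinguish trees from subgraphs.

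We write $\log$ for $\log_2$ and $[R]$ for $\{1,\dots,R\}$. We use ETH in the form that 3CNF formulas with $\nu$ clauses cannot be decided in time $2^{o(\nu)}$ \cite{IPZ01}. Lower bounds are stated for deterministic algorithms.

A \emph{label cover} instance is a bipartite multigraph $(U,U',\mathcal E)$ without isolated vertices, with an alphabet $\Sigma$ for $U$, an alphabet $\{0,1\}^b$ for $U'$ (where $b\ge1$), and a map $\pi_e:\Sigma\to\{0,1\}^b$ for each $e\in\mathcal E$. A labeling $\lambda$ satisfies $e=(u,u')$ if $\pi_e(\lambda(u))=\lambda(u')$. The \emph{value} of the instance is the largest fraction of edges satisfied by a labeling. The PCP theorem \cite{ALMSS98} and parallel repetition \cite{Raz98} give the following.

\begin{fact}\label{fact:raz}
Given a 3CNF formula $\Phi$ with $\nu\ge2$ clauses and $0<\delta\le1/2$, one can construct a label cover instance in time $\nu^{O(\log(1/\delta))}$. The same expression bounds $|\mathcal E|$ and both alphabet sizes. The value is $1$ if $\Phi$ is satisfiable, and at most $\delta$ otherwise.
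\end{fact}

A \emph{network} is a connected graph with two distinguished vertices, its \emph{poles}, whose edges are colored from a given color set. The other vertices are \emph{inner}. A \emph{crossing} is a simple path between the poles. It is \emph{rainbow} if it uses every color exactly once. The network $I_R$ is a path with $R$ edges, colored $1,\dots,R$ in order, whose ends are the poles.

The \emph{product} $A\otimes B$ is obtained by replacing each edge of $A$ with a fresh copy of $B$, whose poles are identified with the ends of the edge. (We fix an order on the poles and on the ends of each edge for this purpose only. The product is then associative.) An edge of color $c'$ in a copy that replaces an edge of color $c$ gets color $(c,c')$.

A simple path that enters a copy of $B$ and does not end inside it must leave through the other pole. So a crossing of $A\otimes B$ consists of an \emph{induced} crossing of $A$, together with a crossing of the copy of $B$ on each of its edges. If $A$ and $B$ have rainbow crossings, so does $A\otimes B$.

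\section{Repetition of Colors}\label{sec:net}

In this section we turn a label cover instance into a network $\Gamma$. We then show that if the value is small, crossings of products of $\Gamma$ miss most colors.

\begin{lemma}\label{lem:gamma}
From a label cover instance one can construct, in time polynomial in $|\mathcal E|$ and the alphabet sizes, a network $\Gamma$ with color set $\mathcal C$ that has the following properties.
\begin{enumerate}
\item The poles are not adjacent, every color appears on some edge, and every crossing has exactly $|\mathcal C|$ edges.
\item If the value is $1$, then $\Gamma$ has a rainbow crossing.
\item Let $Q_1,\dots,Q_m$ be crossings, not necessarily distinct. Choose a color uniformly at random, and let $X$ be the sum over $i$ of the number of edges of this color on $Q_i$. Then $X-m$ has a symmetric distribution. If the value is at most $\delta$ and $m\le1/(2\delta)$, then $\E(X-m)^2\ge m/4$.
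\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=\{0,1\}^b\times\{0,1\}$. For $z=(y,y_0)\in Z$ and $a\in\{0,1\}^b$, put $\chi_z(a)=(-1)^{\langle y,a\rangle+y_0}$. For each $a$, exactly half of the $z$ have $\chi_z(a)=1$. The average of $\chi_z(a)\chi_z(a')$ over $z$ is $1$ if $a=a'$, and $0$ otherwise.

Let $\mathcal C=\mathcal E\times Z$. To each vertex $x$ and each label $a$ of $x$ we associate a path $P(x,a)$. If $x\in U$, it has one edge of color $(e,z)$ for each $e$ incident to $x$ and each $z$ with $\chi_z(\pi_e(a))=1$. If $x\in U'$, it has one edge of color $(e,z)$ for each $e$ incident to $x$ and each $z$ with $\chi_z(a)=-1$. In both cases it has $2^b\deg(x)\ge2$ edges. For each $x$, join the paths $P(x,a)$ in parallel. Joining the resulting graphs in series gives $\Gamma$.

Crossings of $\Gamma$ correspond exactly to labelings, and each has $\sum_x2^b\deg(x)=|\mathcal C|$ edges. A color $(e,z)$ appears on the $U'$ side of $e$ unless $\chi_z\equiv1$, in which case it appears on the $U$ side. This proves the first assertion.

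Let $\lambda_i$ be the labeling of $Q_i$. For $e=(u,u')$ write $a_i=\pi_e(\lambda_i(u))$ and $a'_i=\lambda_i(u')$. For the color $(e,z)$ we have
\begin{equation}\label{eq:X}
X=\sum_{i=1}^m\left(\frac{1+\chi_z(a_i)}2+\frac{1-\chi_z(a'_i)}2\right)=m+\frac12\sum_{i=1}^m\bigl(\chi_z(a_i)-\chi_z(a'_i)\bigr).
\end{equation}
If $m=1$ and $\lambda_1$ satisfies all edges, then $X=1$ for every color. This proves the second assertion.

Flipping $y_0$ negates $X-m$, which gives the symmetry. Squaring in (\ref{eq:X}) and averaging over $z$, we get
\[
\E_z(X-m)^2=\frac14\sum_{i,l}\bigl(\mathbf 1[a_i=a_l]+\mathbf 1[a'_i=a'_l]-2\cdot\mathbf 1[a_i=a'_l]\bigr)\ge\frac m2-\frac12\sum_{i,l}\mathbf 1[a_i=a'_l].
\]
The labeling that follows $\lambda_i$ on $U$ and $\lambda_l$ on $U'$ satisfies at most a $\delta$ fraction of the edges. Averaging over $e$ therefore yields $\E(X-m)^2\ge(m-\delta m^2)/2\ge m/4$.
\end{proof}

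Consider a product $A_1\otimes\dots\otimes A_d$ in which each factor is $\Gamma$ or a path $I_R$, and a crossing $Q$ of it. Choose colors $c_1,\dots,c_d$ of the factors independently and uniformly. Let $X_i$ be the number of edges of color $(c_1,\dots,c_i)$ on the crossing of $A_1\otimes\dots\otimes A_i$ induced by $Q$, and let $X_0=1$. Thus $\Pr[X_i>0]$ is the fraction of colors that appear on this induced crossing.

If $A_i$ is a path, then $X_i=X_{i-1}$. So $X_i$ depends on $i$ only through the number $\tau$ of factors $\Gamma$ among $A_1,\dots,A_i$, and we denote it by $Y_\tau$. Put $\rho_\tau=\Pr[Y_\tau>0]$. Since $Y_\tau=0$ implies $Y_{\tau+1}=0$, we have $1=\rho_0\ge\rho_1\ge\cdots$.

\begin{lemma}\label{lem:die}
Let $H\ge1$. Suppose that the label cover instance has value at most $1/(2H)$, and that the product has $q\le H$ factors $\Gamma$. Then
\[
\sum_{\tau=0}^{q-1}\rho_\tau\le16\ln(eH)+1.
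\]
\end{lemma}

\begin{proof}
Let $A_i=\Gamma$, condition on $c_1,\dots,c_{i-1}$, and let $m=X_{i-1}$. The $m$ edges counted by $X_{i-1}$ are replaced by $m$ crossings of $\Gamma$, and $X_i$ counts the edges of color $c_i$ on them. By Lemma \ref{lem:gamma}, $X_i$ is symmetric about $m$, and its variance is at least $m/4$ if $m\le H$. In particular $\E Y_\tau=1$ for all $\tau$.

Let $f(x)=x\ln(eH/x)$ for $0<x\le H$, with $f(0)=0$ and $f(x)=H$ for $x>H$. By Lemma \ref{lem:f},
\[
\E f(Y_{\tau+1})\le\E f(Y_\tau)-\frac1{16}\Pr[1\le Y_\tau\le H].
\]
Since $f\ge0$ and $f(Y_0)=\ln(eH)$, summing gives $\sum_{\tau<q}\Pr[1\le Y_\tau\le H]\le16\ln(eH)$. By Markov's inequality, $\sum_{\tau<q}\Pr[Y_\tau>H]\le q/H\le1$.
\end{proof}

\section{Lower Bounds}\label{sec:lb}

In this section we reduce satisfiability to the construction of low and light trees. The reduction takes a formula $\Phi$ with $\nu\ge2$ clauses, a number of levels $k\ge2$, an integer slack $\sigma\ge1$, and a number of vertices $n$.

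\subsection{The Construction}

Set
\[
t=128\lceil\log k\rceil,\qquad H=tk,\qquad R=12\sigma+3.
\]
To compare $t$ with the bound of Lemma \ref{lem:die}, put $l=\lceil\log k\rceil\ge1$. Then $\ln t\le4+l$ and $\ln k\le l$, so
\begin{equation}\label{eq:t}
16\ln(eH)+1\le81+32l\le t.
\end{equation}
Apply Fact \ref{fact:raz} with $\delta=1/(2H)$, and let $\Gamma$ be the resulting network. Let $K$ be the product of $t$ copies of $\Gamma$. It has $M=|\mathcal C|^t$ colors, which we treat as single letters.

\paragraph{The backbone.} Let $G_0$ be a single edge, whose color is the empty word. For $j\in[k]$ let
\[
G_j=G_{j-1}\otimes I_R\otimes K.
\]
The \emph{backbone} is $G_k$, and $rt$ is one of its poles. It has $L=(RM)^k$ colors, and every crossing of it has $L$ edges.

Step $j$ replaces each edge of $G_{j-1}$, of color $g$ say, by a \emph{chain} of $R$ copies of $K$. We give the $r$th copy, and each of its inner vertices, the \emph{type} $(g,r)$. The vertex shared by the $r$th and $(r+1)$st copies gets the type $(g,r+\frac12)$. A vertex keeps its type in later steps. Every backbone vertex other than the two poles thus has exactly one type.

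The subgraph of $G_k$ into which a copy of $K$ from step $j$ grows is a \emph{block of level $j$}, and it has the type of that copy. We use the following consequences of the definition.
\begin{itemize}
\item Two blocks are nested or edge-disjoint, and a block meets the rest of the backbone only in its poles.
\item The type of every inner vertex of a block begins with the type of the block.
\item The blocks of level $j$ have $N_j=R(RM)^{j-1}$ different types.
\item For $j\ge i$, a crossing of a level-$i$ block crosses exactly $N_j/N_i$ blocks of level $j$.
\end{itemize}

\paragraph{Hubs.} For every type $\theta$, including those that end in a half-integer, add a new vertex called the \emph{hub} of $\theta$. Join it to each backbone vertex of type $\theta$ by a new path of $L$ edges, called a \emph{link}. The hub and the inner vertices of its links also get type $\theta$. Finally, attach leaves to $rt$ until there are $n$ vertices. This is the graph $G$.

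\paragraph{Weights.} Every backbone edge lies in a unique block of level $k$. It is \emph{heavy} if it is incident to a pole of that block. Heavy edges have weight $n$, and all other edges of $G$ have weight $1$. A crossing of a level-$k$ block has exactly two heavy edges. We set
\[
h=3L,\qquad W=3N_kn.
\]

\begin{lemma}\label{lem:size}
There is an absolute constant $C\ge1$ such that $G$ is well defined, and can be constructed in time polynomial in $n$, whenever
\begin{equation}\label{eq:n}
\log n\ge Ck\bigl(\log(2\sigma)+\log^2k\cdot\log\nu\bigr).
\end{equation}
Moreover, $G$ is a metric graph.
\end{lemma}

\begin{proof}
The network $\Gamma$ has $\gamma=\nu^{O(\log H)}=\nu^{O(\log k)}$ edges. The backbone has $e_0=(R\gamma^t)^k\ge L$ edges and at most $e_0+1$ vertices. There are at most $e_0$ links, so before the leaves are attached there are at most $3e_0^2$ vertices. Since $t=O(\log k)$, condition (\ref{eq:n}) with a suitable $C$ gives $n>3e_0^2$. In particular $h<n$.

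An edge of weight $1$ is a minimum-weight path. Apart from the leaves at $rt$, such edges join vertices of equal type. A heavy edge joins an inner vertex of a level-$k$ block to a pole of this block, and the pole has a different type or none. Hence every path between the ends of a heavy edge contains a heavy edge.
\end{proof}

\begin{lemma}\label{lem:yes}
If $\Phi$ is satisfiable, then $G$ has a spanning tree of depth at most $h$ and weight at most $W$.
\end{lemma}

\begin{proof}
The backbone has a rainbow crossing $P$. For each $j$ it induces a rainbow crossing of $G_{j-1}$, so for each color $g$ it runs through a whole chain that replaces an edge of color $g$. It follows that $P$ contains a vertex of every type.

Take the union of $P$, all links, and the leaves at $rt$. In this subgraph the vertices of $P$ are within $L$ hops of $rt$, the hubs are within $2L$ hops, and all vertices are within $3L$ hops. Its heavy edges are the $2N_k$ heavy edges of $P$. A BFS tree of it has weight less than $2N_kn+n\le W$.
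\end{proof}

\subsection{Low Subgraphs Cross Many Types}

We say that a subgraph $F$ of $G$ \emph{crosses} a block if it contains a crossing of that block. Let $p_j(F)$ be the fraction of the $N_j$ block types of level $j$ for which $F$ crosses at least one block. The next lemma holds whether or not $\Phi$ is satisfiable.

\begin{lemma}\label{lem:low}
If a spanning subgraph $F$ has hop-radius at most $\sigma h$, then $p_j(F)\ge1/5$ for every $j\in[k]$.
\end{lemma}

\begin{proof}
Fix a color $g$ of $G_{j-1}$. It suffices to find $R/5$ values $r\in[R]$ such that $F$ crosses a block of type $(g,r)$.

For $r\in\{1,\frac32,2,\dots,R\}$, let the \emph{layer} $V_r$ be the set of vertices of $G$ whose type begins with $(g,r)$. For integer $r$, it consists of the inner vertices of all blocks of type $(g,r)$, together with their hubs and links. For half-integer $r$, it consists of the backbone vertices of type $(g,r)$, together with their hub and links. A link never leaves a layer. The poles of a block are not adjacent. Hence an edge with one end in $V_r$ has its other end in $V_{r-1/2}$, $V_r$ or $V_{r+1/2}$, with one exception: an edge from $V_1$ or $V_R$ may lead to an end of a chain, which lies in no layer. The root lies in no layer either.

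Let $r_0=6\sigma+2$, and let $Q$ be a simple path in $F$ from the hub of $(g,r_0)$ to $rt$ with at most $\sigma h=3\sigma L$ hops. After each hub it visits, $Q$ runs along a whole link of that hub. So it visits at most $3\sigma$ hubs.

Before $Q$ first leaves the union of the layers, it reaches $V_1$ or $V_R$. Suppose that it reaches $V_R$; the other case is symmetric. Consider any of the $6\sigma$ integers $r$ with $r_0<r<R$. Take the first visit of $Q$ to $V_{r+1/2}$, and its last visit to $V_{r-1/2}$ before that. The subpath $Q_r$ between these visits has all its inner vertices in $V_r$.

The layers are disjoint, so at least $3\sigma$ of these subpaths contain no hub in their interior. Such a subpath uses no link edge, because it cannot turn back inside a link. Inner vertices of different blocks of level $j$ are not adjacent, so its inner vertices all lie in one block of type $(g,r)$. Its ends are the two poles of that block. Thus $F$ crosses a block of type $(g,r)$ for at least $3\sigma\ge R/5$ values of $r$.
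\end{proof}

\subsection{Subgraphs that Cross Many Types Are Heavy}

If $\Phi$ is satisfiable, a single path with $2N_k$ heavy edges has $p_j=1$ at all $k$ levels. We now show that otherwise the levels must be paid for separately.

\begin{lemma}\label{lem:heavy}
If $\Phi$ is unsatisfiable, then every subgraph $F$ of $G$ has at least $N_k\sum_{j=1}^kp_j(F)$ heavy edges.
\end{lemma}

\begin{proof}
We select paths in $F$ level by level, for $i=1,\dots,k$. For each level-$i$ block that is crossed by $F$ but not by a previously selected path, we select one crossing of it in $F$. In the end, every block crossed by $F$ is crossed by a selected path.

The selected paths are edge-disjoint. Indeed, blocks of the same level are edge-disjoint. Also, if a path selected at an earlier level uses an edge of a block $B$, then it crosses $B$, and no path is selected for $B$.

Let $Q$ be the path selected for a level-$i$ block $B$. It has $2N_k/N_i$ heavy edges. The block $B$ is a copy of the product
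\[
K\otimes I_R\otimes K\otimes\dots\otimes I_R\otimes K,
\]
which has $t(k-i+1)\le H$ factors $\Gamma$. Let $\rho_\tau$ be the fractions that Section \ref{sec:net} associates with $Q$.

For $j\ge i$, there are $N_j/N_i$ block types of level $j$ that begin with the type of $B$. They correspond to the colors of the partial product that ends with the $(j-i)$th factor $I_R$, which is the empty product if $j=i$. This partial product has $t(j-i)$ factors $\Gamma$. Hence the level-$j$ blocks crossed by $Q$ have exactly $\rho_{t(j-i)}N_j/N_i$ different types.

Since the $\rho_\tau$ are non-increasing, Lemma \ref{lem:die} and (\ref{eq:t}) give
\[
\sum_{j=i}^k\rho_{t(j-i)}\le1+\frac1t\sum_{\tau=1}^{t(k-i)}\rho_\tau\le1+\frac{16\ln(eH)+1}t\le2.
\]
Each type of level $j$ counts $1/N_j$ towards $p_j(F)$. So the types crossed by $Q$ account for at most $2/N_i$ in $\sum_jp_j(F)$. This is the number of heavy edges of $Q$ divided by $N_k$. Summing over the selected paths proves the lemma.
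\end{proof}

\begin{theorem}\label{thm:red}
Given a 3CNF formula $\Phi$ with $\nu\ge2$ clauses and integers $k\ge2$, $\sigma\ge1$ and $n$ that satisfy (\ref{eq:n}), one can construct in time polynomial in $n$ a rooted $n$-vertex metric graph with weights in $\{1,n\}$, and integers $h$ and $W$, such that the following hold.
\begin{enumerate}
\item If $\Phi$ is satisfiable, some spanning tree has depth at most $h$ and weight at most $W$.
\item If $\Phi$ is unsatisfiable, every spanning subgraph of hop-radius at most $\sigma h$ has weight at least $kW/15$.
\end{enumerate}
\end{theorem}

\begin{proof}
The construction and the first assertion are Lemmas \ref{lem:size} and \ref{lem:yes}. By Lemmas \ref{lem:low} and \ref{lem:heavy}, a subgraph as in the second assertion has at least $kN_k/5$ heavy edges. Their weight is at least $kN_kn/5=kW/15$.
\end{proof}

\section{Inapproximability}\label{sec:inapx}

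It remains to choose the parameters. Let $c=1/(96C)$, where $C$ is the constant of Lemma \ref{lem:size}. The functions $\beta(n)$ and $s(n)$ below are assumed to be computable in time polynomial in $n$.

\begin{theorem}\label{thm:hard}
Let $\beta=\beta(n)\ge1$. In each of the following cases there is no $(n^{c/\beta},\beta)$-approximation with the stated running time, even on metric graphs with two edge weights.
\begin{enumerate}
\item $\beta$ is constant and the time is polynomial, unless $\mathrm P=\mathrm{NP}$.
\item $\beta\le\log^{1-\epsilon}n$ for a constant $\epsilon>0$ and the time is quasi-polynomial, unless every problem in NP has a quasi-polynomial algorithm.
\item $\beta\le c\log n/(a(\log\log n)^3)$ and the time is $2^{O(\log^an)}$ for a constant $a\ge1$, unless ETH fails.
\end{enumerate}
The same holds with hop-diameter in place of depth. It also holds for algorithms that are given a weight budget, may exceed it by a factor $\beta$, and approximate the minimum depth within $n^{c/\beta}$.
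\end{theorem}

\begin{proof}
Let $s=n^{c/\beta}$, let $\sigma$ be an integer between $2s$ and $4s$, and let $k=\lfloor15\beta\rfloor+1\le16\beta$. Suppose that (\ref{eq:n}) holds, and run the algorithm on the instance of Theorem \ref{thm:red}. In the hop-diameter version we give it the bound $2h$, and in the budget version the budget $W$.

If $\Phi$ is satisfiable, the algorithm returns a spanning tree of depth at most $2sh\le\sigma h$ and weight at most $\beta W<kW/15$. If $\Phi$ is unsatisfiable, no such tree exists. So one run decides $\Phi$.

We have $\log(2\sigma)\le3+(c/\beta)\log n$ and $Ckc/\beta\le1/2$. Hence (\ref{eq:n}) follows from
\begin{equation}\label{eq:suff}
32C\beta\bigl(3+\log^2(16\beta)\cdot\log\nu\bigr)\le\log n.
\end{equation}
We may assume that $\nu$ is large.

\emph{Case 1.} A sufficiently large constant power $n$ of $\nu$ satisfies (\ref{eq:suff}).

\emph{Case 2.} Take $\log n=\lceil\log\nu\rceil^{\lceil2/\epsilon\rceil}$, so that $n$ is quasi-polynomial in $\nu$. Then $\log\nu\le\log^{\epsilon/2}n$, and the left side of (\ref{eq:suff}) is $O(\log^{1-\epsilon/2}n\cdot(\log\log n)^2)=o(\log n)$.

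\emph{Case 3.} Take $\log n=\lceil\nu^{1/(2a)}\rceil$, so that the total time is $2^{O(\sqrt\nu)}$. Then $\log\nu\le2a\log\log n$ and $16\beta\le\log n$. The left side of (\ref{eq:suff}) is at most $96C\beta a(\log\log n)^3\le\log n$.
\end{proof}

\begin{corollary}\label{cor:hard}
Let $2\le s(n)\le n^c$ and $a\ge1$. Under ETH, no algorithm with running time $2^{O(\log^an)}$ and slack $s$ has ratio
\[
\frac{c\log n}{\max\{\log s,\ a(\log\log n)^3\}}.
\]
\end{corollary}

\begin{proof}
Call this quantity $\beta$. For large $n$ we have $\beta\ge1$ and $s\le n^{c/\beta}$, so the third case of Theorem \ref{thm:hard} applies.
\end{proof}

In the same way, the second case rules out ratio $c\log^{1-\epsilon}n$ for every slack up to $2^{\log^\epsilon n}$, assuming only that NP has no quasi-polynomial algorithms.

\section{Upper Bounds}\label{sec:ub}

In this section we obtain ratio $O(\log n/\log s)$ for every slack $s\ge2$. Throughout, $n$ is sufficiently large, and $T^*$ is a spanning tree of depth at most $h$ and weight $\OPT_h$.

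\subsection{Upper Bounds for High Slack}

The tradeoff in this range is due to Kapoor and Sarwat \cite{KS07}, building on \cite{MRS98}. We include a short proof in the form that we need.

\begin{lemma}\label{lem:ks}
For every integer $1\le q\le\log n$ there is a polynomial-time $(2q\cdot n^{1/q},2q)$-approximation.
\end{lemma}

\begin{proof}
Let $\omega_h(u,v)$ be the minimum weight of a path from $u$ to $v$ with at most $2h$ hops. It is computable by the Bellman--Ford algorithm. Let $S$ be a vertex set containing $rt$. List $S$ in depth-first order of $T^*$, and join consecutive vertices by their paths in $T^*$. These paths have at most $2h$ hops each, and use each edge at most twice. So a minimum spanning tree of $S$ under $\omega_h$ has weight at most $2\OPT_h$.

Let $p=\lceil n^{1/q}\rceil$. Start with $S=V$ and repeat the following $q$ times. Compute this minimum spanning tree, root it at $rt$, and buy the paths that realize its edges. Among the residue classes of depth modulo $p$, choose one that contains at most a $1/p$ fraction of $S\setminus\{rt\}$. Replace $S$ by this class together with $rt$.

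Every vertex of the old set is within $p-1$ tree edges of the new set, hence within $2h(p-1)$ hops of it. After $q$ rounds only $rt$ remains. The bought subgraph has hop-radius at most $2qh(p-1)\le2qn^{1/q}h$ and weight at most $2q\OPT_h$.
\end{proof}

\subsection{Upper Bounds for Low Slack}

We use the following result of Ghuge and Nagarajan \cite[Theorem 1.1]{GN20}.

\begin{fact}\label{fact:gn}
Consider a rooted directed graph on $n'$ vertices with non-negative integer arc costs, a budget $B\ge1$, and a monotone submodular function on vertex sets with polynomially bounded non-negative integer values. In deterministic time $(n'\log(2B))^{O(\log^2n')}$ one can find an arborescence at the root, of cost at most $B$, whose value is within a factor $O(\log n'/\log\log n')$ of the best value of such an arborescence.
\end{fact}

Let $\alpha=O(\log n/\log\log n)$ be an integer that bounds this factor for $n'\le n^2$. For a set $S$ containing $rt$, let $\res(S)$ be the total weight of the edges that join the vertices of $V\setminus S$ to their parents in $T^*$. Thus $\res(\{rt\})=\OPT_h$. The algorithm does not know these values.

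An edge set $F$ \emph{reaches} $v$ from $S$ if it contains a path of at most $h$ hops from $S$ to $v$. The edges counted in $\res(S)$ reach every vertex from $S$, since each vertex can climb to its nearest ancestor in $S$.

\begin{lemma}\label{lem:list}
Let $J=8\alpha\lceil\ln n\rceil$. Given $S\ne V$ containing $rt$ and a budget $B\ge\res(S)$, one can compute in quasi-polynomial time edge sets $F_1,\dots,F_J$, each of weight at most $B$, such that every $v\notin S$ is reached from $S$ by at least $J/(8\alpha)$ of them.
\end{lemma}

\begin{proof}
Form a directed graph with a root and with vertices $(v,i)$ for $v\notin S$ and $i\in[h]$. For each edge $(u,v)$ outside $S$, in both directions, and each $i<h$, add an arc from $(u,i)$ to $(v,i+1)$ of cost $\omega(u,v)$. For each $v\notin S$ with a neighbor in $S$, add an arc from the root to $(v,1)$ whose cost is that of the lightest edge from $v$ to $S$.

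An arborescence \emph{covers} $v$ if it contains some $(v,i)$. It projects to an edge set of no greater weight that reaches all covered vertices from $S$. Conversely, the edges counted in $\res(S)$ give an arborescence of cost at most $B$ that covers all of $V\setminus S$.

We maintain weights $\mu(v)$ on $V\setminus S$, initially $1$. In each of $J$ iterations, let $\bar\mu$ be their sum and put $\mu'(v)=\lfloor2n\mu(v)/\bar\mu\rfloor$. The numbers $\mu'(v)$ sum to at least $n$. Apply Fact \ref{fact:gn} with the total $\mu'$-weight of the covered vertices as the objective. The result covers $\mu'$-weight at least $n/\alpha$, hence $\mu$-weight at least $\bar\mu/(2\alpha)$. Its projection is the next set $F_i$. Then halve $\mu$ on the covered vertices.

Each iteration multiplies $\bar\mu$ by at most $1-1/(4\alpha)$. If $v$ is covered $m_v$ times in total, then
\[
2^{-m_v}\le n\cdot e^{-J/(4\alpha)}\le e^{-J/(8\alpha)}.
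\]
Hence $m_v\ge J/(8\alpha)$.
\end{proof}

\begin{lemma}\label{lem:stage}
In Lemma \ref{lem:list}, suppose also that $B\le2\res(S)$. For every $x\ge1$, some subfamily of $F_1,\dots,F_J$ has a union $F$ of weight at most $32\alpha x\cdot\res(S)$ with the following property. The set $S'$ of vertices that $F$ reaches from $S$ satisfies $\res(S')\le e^{-x}\res(S)$, and $S'=V$ if $x\ge\ln n$.
\end{lemma}

\begin{proof}
If $x\ge\ln n$, take all $J\le16\alpha x$ sets. Otherwise, sample $\lceil8\alpha x\rceil\le16\alpha x$ of them independently and uniformly. Each $v\notin S$ is missed with probability at most $(1-1/(8\alpha))^{8\alpha x}\le e^{-x}$. Since $\res(S')$ is a sum of fixed weights over the missed vertices, its expectation is at most $e^{-x}\res(S)$. Some outcome attains this bound.
\end{proof}

\begin{theorem}\label{thm:low}
For every integer $1\le j\le\log^*n$ there is a deterministic quasi-polynomial algorithm with slack $j$ and ratio
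\[
O\left(\frac{\log n}{\log\log n}\cdot\max\{1,\log^{(j)}n\}\right).
\]
\end{theorem}

\begin{proof}
The algorithm starts from $S_0=\{rt\}$ and runs at most $j$ stages. Stage $i$ branches over all powers of two $1\le B\le2\omega(E)$, and runs the procedure of Lemma \ref{lem:list} on $S_{i-1}$ and $B$. It then branches over all subfamilies of the resulting list, buys the union, and lets $S_i$ be the set that this union reaches from $S_{i-1}$. A branch succeeds when $S_i=V$.

A successful branch has bought a spanning subgraph of hop-radius at most $jh$. We return a BFS tree of the lightest one. There are at most $(2^J(2+\log\omega(E)))^j$ branches and $J=O(\log^2n)$, so the time is quasi-polynomial.

To bound the weight, let $x_j=\ln n$, and let $x_i=1+\ln x_{i+1}$ for $i<j$. All $x_i$ are at least $1$. For $x\ge1$ we have $1+\ln x\le x$, and for $x\ge10$ we have $1+\ln x\le\log x$. By induction, $x_1\le\max\{10,\log^{(j)}n\}$.

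Consider the branch that at stage $i$ picks $B$ between $\res(S_{i-1})$ and $2\res(S_{i-1})$, and picks the subfamily of Lemma \ref{lem:stage} for $x=x_i$. It succeeds by stage $j$. It satisfies $\res(S_i)\le e^{-x_i}\res(S_{i-1})$, and so $\res(S_i)\le e^{-i}\OPT_h$. For $i\ge2$ we have $x_ie^{-x_{i-1}}=1/e$, whence
\[
x_i\cdot\res(S_{i-1})\le\frac{\res(S_{i-2})}e\le e^{-(i-1)}\OPT_h.
\]
The total weight is therefore at most
\[
32\alpha\sum_ix_i\cdot\res(S_{i-1})\le32\alpha(x_1+1)\OPT_h.\qedhere
\]
\end{proof}

\noindent{\bf Remark:} Suppose that edges have non-negative integer lengths $\ell$, that depth is measured by $\ell$, and that $h$ is polynomial in $n$. In Lemma \ref{lem:list} use the layers $0,\dots,h$, and let the arcs of an edge $e$ advance by $\ell(e)$ layers, with the root in layer $0$. The directed graph still has polynomial size and the rest of the proof is unchanged, so Theorem \ref{thm:low} holds in this setting as well.

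\begin{corollary}\label{cor:upper}
For every $2\le s\le n$ there is a deterministic $(s,O(\log n/\log s))$-approximation that runs in quasi-polynomial time. For $s\ge16\log^2n$ it runs in polynomial time.
\end{corollary}

\begin{proof}
For $s\ge16\log^2n$, use Lemma \ref{lem:ks} with $q=\lceil2\log n/\log s\rceil$. Both $2q$ and $n^{1/q}$ are at most $\sqrt s$.

For smaller $s$ use Theorem \ref{thm:low}. If $s\ge\log^*n$, take $j=\log^*n$; the ratio is $O(\log n/\log\log n)$, and $\log s=O(\log\log n)$. If $3\le s<\log^*n$, take $j=3$, and note that $\log s=O(\log\log n/\log\log\log n)$. If $2\le s<3$, take $j=2$.
\end{proof}

\appendix
\section{Properties of the Potential Function}\label{app}

Let $H\ge1$, and let $f$ be the function from the proof of Lemma \ref{lem:die}.

\begin{lemma}\label{lem:f}
Let $X\ge0$ be a random variable with finitely many values and mean $m$. Then $\E f(X)\le f(m)$. If in addition $0<m\le H$, the distribution of $X-m$ is symmetric, and $\E(X-m)^2\ge m/4$, then $\E f(X)\le f(m)-1/16$.
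\end{lemma}

\begin{proof}
The function $f$ is continuous on $[0,\infty)$. Its derivative is $\ln(H/x)$ on $(0,H]$ and $0$ beyond $H$. So $f$ is concave, and the first assertion is Jensen's inequality.

For the second, note that $f''(x)=-1/x\le-1/m$ on $(0,m)$. Using Taylor's theorem to the left of $m$ and concavity to its right, we get for all $x\ge0$
\[
f(x)\le f(m)+f'(m)(x-m)-\frac{(x-m)^2}{2m}\cdot\mathbf 1[x<m].
\]
Take expectations. The linear term vanishes. By symmetry, the last term has expectation $\E(X-m)^2/(4m)\ge1/16$.
\end{proof}

\end{document}
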